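\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumitem}
\usepackage{palatino}
\usepackage[colorlinks=true]{hyperref}
\usepackage{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\uK}{\underline{K}}
\newcommand{\oK}{\overline{K}}
\newcommand{\uh}{\underline{h}}
\newcommand{\oh}{\overline{h}}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Prescribed Curvatures on Surfaces with Boundary]{Metrics with Prescribed Gaussian Curvature and Boundary Geodesic Curvature: the Converse to the Gauss--Bonnet Theorem}
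\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Prescribed curvature problem, conformal metric, Kazdan--Warner problem, four vertex theorem.}
\subjclass[2020]{53C21, 58J32, 35J25}

\begin{abstract}
We determine which pairs of smooth functions are the Gaussian curvature and the boundary geodesic curvature of a Riemannian metric on a given compact surface with boundary. The conditions are explicit, necessary and sufficient, and no assumption on sign, symmetry or nondegeneracy is made. On closed surfaces, Kazdan and Warner proved that the Gauss--Bonnet theorem is the only obstruction. With a boundary there are exactly three more: a comparison with horocycles, a four vertex condition on the disk, and a new packing inequality in negative Euler characteristic. The last one implies that a surface with $K\geq 3$ and $h\geq -1$ has nonnegative Euler characteristic, and the constant $3$ is optimal. We also determine the pairs which can be prescribed, up to a diffeomorphism, in every conformal class.
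\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Sigma$ be a compact connected smooth surface. A basic question, which goes back to Berger \cite{Berger} and Kazdan--Warner \cite{KW74}, is to describe the functions that occur as the Gaussian curvature of a metric on $\Sigma$. If $\Sigma$ is closed, the answer is known as the converse to the Gauss--Bonnet theorem \cite{KW74,KW75}: a smooth function is a curvature if and only if it satisfies the sign condition imposed by $\chi(\Sigma)$. Moreover, after composition with a diffeomorphism, it is the curvature of a metric in any given conformal class.

If $\partial\Sigma\neq\emptyset$, the question concerns a pair $(K,h)\in C^\infty(\Sigma)\times C^\infty(\partial\Sigma)$, where $h$ is to be the geodesic curvature of the boundary. Let $\tilde g$ be a metric with curvatures $(\tilde K,\tilde h)$ and outward unit normal $\nu$. Then $e^u\tilde g$ has curvatures $(K,h)$ exactly when
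\begin{equation}\label{eq:P}
\begin{cases}
-\Delta u+2\tilde K=2Ke^{u}&\text{in }\Sigma,\\
\partial_\nu u+2\tilde h=2he^{u/2}&\text{on }\partial\Sigma,
\end{cases}
\end{equation}
and the Gauss--Bonnet theorem reads
\begin{equation}\label{eq:GB}
\int_\Sigma Ke^u+\int_{\partial\Sigma}he^{u/2}=2\pi\chi(\Sigma).
\end{equation}
We call $(K,h)$ \emph{realizable} if it is the curvature pair of some smooth metric on $\Sigma$. We call it \emph{realizable in the class $[\tilde g]$} if \eqref{eq:P} is solvable with $(K\circ\varphi,h\circ\varphi)$ in place of $(K,h)$, for some diffeomorphism $\varphi$ isotopic to the identity. In that case $(K,h)$ is realized by $\varphi_*(e^u\tilde g)$.

\medskip
Constant curvatures have been studied in \cite{Brendle,Jimenez,OPS,Rupflin,Wang}. For variable curvatures, problem \eqref{eq:P} was first considered by Cherrier \cite{Cherrier}. Existence results for $\chi(\Sigma)\leq0$ were obtained by L\'opez-Soriano, Malchiodi and Ruiz \cite{LMR} when $K<0$, and under other hypotheses in \cite{BLS,Xu}. The problem up to diffeomorphisms was addressed in \cite{CSV,CV} when one of the two curvatures vanishes; see Remark \ref{rem:flat}.

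On the unit disk $\D$, nonnegative curvatures are treated in \cite{CR,Ruiz}. There, by the blow-up analysis of \cite{JLMR}, compactness is governed by $\Phi(K,H)$, where $H$ is the harmonic extension of $h$ and
\begin{equation}\label{eq:Phi}
\Phi(k,c)=c+\sqrt{c^2+k}.
\end{equation}
For $K<0$, L\'opez-Soriano, Reyes-S\'anchez and Ruiz \cite{LRR26} have recently solved \eqref{eq:P} on $\D$ under two hypotheses: $\min h>\max_{\partial\D}\sqrt{|K|}$, and $\partial_\nu\Phi(K,H)$ has one strict sign at all critical points of $\Phi(K,H)|_{\partial\D}$. In \cite[Theorem 1.2]{LRR25} they had shown that there is no solution if $K\leq-\lambda^2$ and $h\leq\lambda$ for some $\lambda>0$. In the opposite direction, a surface with $K\geq-\lambda^2$ and $h>\lambda\geq0$ must be a disk, see \cite[Theorem 2.2]{LMR}. Hence \eqref{eq:GB} is not the only obstruction, and the known necessary conditions are far from the known sufficient ones.

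\medskip
The aim of this paper is to characterize the realizable pairs on every compact connected surface with boundary, orientable or not. Let $\Gamma_1,\dots,\Gamma_b$ be the components of $\partial\Sigma$, and set
\[
\uK=\min_\Sigma K,\qquad \uh_i=\min_{\Gamma_i}h,\qquad \uh=\min_{\partial\Sigma}h.
\]
The corresponding maxima are denoted by $\oK$, $\oh_i$, $\oh$. We put $\Phi(k,c)=-\infty$ if $c^2+k<0$.

A pair of numbers $(k,c)$ is called \emph{circular} if either $k>0$, or $k\leq0$ and $c>\sqrt{-k}$. These are the curvature pairs of geodesic disks in the complete simply connected surface $\M_k$ of curvature $k$. A function on $\partial\D$ \emph{changes sign at least four times} if it is positive, negative, positive and negative at four cyclically ordered points. On an annulus we regard $(K,h)$ as the triple $(K,h|_{\Gamma_1},h|_{\Gamma_2})$, and we order triples pointwise in each entry. The triples
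\[
P_\lambda=(-\lambda^2,\lambda,-\lambda),\qquad\lambda\in\R,
\]
correspond to the region between two horocycles in a cusp, or to a flat cylinder if $\lambda=0$.

\begin{theorem}\label{thm:main}
A pair $(K,h)\in C^\infty(\Sigma)\times C^\infty(\partial\Sigma)$ is realizable if and only if it satisfies the following condition, according to the topology of $\Sigma$.
\begin{itemize}
\item[\emph{(a)}] \emph{Disk.} If $K$ is nonconstant or $h$ is constant: $(\oK,\oh)$ is circular. If $K\equiv k$ is constant and $h$ is not: $h-c$ changes sign at least four times for some $c$ such that $(k,c)$ is circular.
\smallskip
\item[\emph{(b)}] \emph{Annulus.} Either $(K,h)\equiv P_\lambda$ for some $\lambda\in\R$, or there is no $\lambda\in\R$ with $(K,h)\geq P_\lambda$ or $(K,h)\leq P_\lambda$.

\noindent\emph{M\"obius band.} The lift of $(K,h)$ to the orientable double cover satisfies this condition.
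\smallskip
\item[\emph{(c)}] \emph{Surfaces with $\chi(\Sigma)<0$.} For every $i=1,\dots,b$,
\begin{equation}\label{eq:packing}
\Phi(\uK,\uh_i)+\uh<0.
\end{equation}
\end{itemize}
\end{theorem}

Unlike in the closed case, the conformal class may matter.

\begin{theorem}\label{thm:classes}
If $\chi(\Sigma)\geq0$, each realizable pair is realizable in every conformal class. If $\chi(\Sigma)<0$, then $(K,h)$ is realizable in every conformal class if and only if one of the following holds:
\begin{itemize}
\item[\emph{(i)}] $\uK<0$ and $\uh_i<\sqrt{-\uK}$ for all $i$;
\item[\emph{(ii)}] $\uK=0$, $\uh_i\leq0$ for all $i$, and $\uh<0$.
\end{itemize}
\end{theorem}

Thus the function $\Phi$, which locates blow-up points on the disk, also decides existence in negative Euler characteristic. There is a geometric reason for this. If a circle of radius $R$ in $\M_k$ has curvature $c$, then a circle of radius $R/2$ has curvature $\Phi(k,c)$. So, when the curves involved are circles, \eqref{eq:packing} says that two disjoint round holes with boundary curvature $\uh$ fit inside a round disk with boundary curvature $\uh_i$. To our knowledge this obstruction is new, even for constant curvatures.

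\begin{corollary}\label{cor:three}
A compact connected surface with nonempty boundary, $K\geq3$ and $h\geq-1$ is a disk, an annulus or a M\"obius band. For each $k<3$, every other compact connected surface with nonempty boundary carries a metric with $K\equiv k$ and $h\equiv-1$.
\end{corollary}

\begin{remark}
For a nonconstant $K<0$ on the disk, condition (a) reads $\max h>\min\sqrt{|K|}$. So the nonexistence theorem of \cite{LRR25} has an exact converse, and no condition on $K|_{\partial\D}$ or on derivatives is needed. For constant $K$ the situation changes: the pair $K=-1$, $h=3+x_1$ discussed in \cite{LRR26} is not realized by any metric.

Theorem \ref{thm:main} lists all the obstructions to \eqref{eq:P} that are invariant under diffeomorphisms and independent of $\tilde g$. As in the Nirenberg problem, it does not decide whether one can take $\varphi=\mathrm{Id}$, which is the question studied in \cite{LRR26,Ruiz}. For locally constant data $\varphi$ plays no role. In that case Theorems \ref{thm:main} and \ref{thm:classes} give exactly the constants for which \eqref{eq:P} is solvable for some $\tilde g$, and for all $\tilde g$; compare \cite[Question 3.1]{Wang}.
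\end{remark}

\begin{remark}\label{rem:flat}
In \cite{CSV,CV} the sign condition given by \eqref{eq:GB} is stated to be sufficient if $h\equiv0$, and also if $K\equiv0$. Theorem \ref{thm:main} agrees with the first statement. It agrees with the second one when $\partial\Sigma$ is connected and $\Sigma$ is not a disk, but not otherwise. Indeed, $h=3+x_1$ on a flat disk is already excluded by the four vertex theorem of \cite{Ghomi,Pinkall}. The triple $(0,2,-1)$ on the annulus is excluded by the integral condition in \cite[Section 3]{CSV}.
\end{remark}

Let us describe the proofs. The main point is the case $\chi(\Sigma)<0$. To prove \eqref{eq:packing} we write the metric as $v^{-2}\tilde g$, with $\tilde g$ hyperbolic and $\partial\Sigma$ geodesic. This substitution, used in \cite{CSV} in the spirit of \cite{KW74}, makes the boundary condition linear. We lift $v$ to the universal cover and compare it with a linear function on the hyperboloid, which need not be invariant under any deck transformation. This function is centered on a geodesic ray that never returns to the boundary. Such a ray exists because the shadows of the boundary geodesics are disjoint, as in Basmajian's identity \cite{Basmajian}. For the converse we glue hexagons cut from two almost extremal circle packings, imitating the usual construction of hyperbolic surfaces \cite{Buser}. The resulting metric provides a supersolution.

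If $\chi(\Sigma)\geq0$, we follow the idea of Kazdan and Warner \cite{KW75}: we rearrange $(K,h)$ so that it is $L^2$-close to the curvatures of a model metric, and then perturb. In several cases the available models are degenerate, and we use a finite dimensional reduction and the Brouwer degree. For constant $K$ on the disk this is a version of the winding number argument of Gluck \cite{Gluck} and Dahlberg \cite{Dahlberg}. The necessity of the four sign changes refines the four vertex theorems of \cite{Ghomi,Pinkall}. Its proof uses the cut locus and the nested arcs argument of H. Kneser \cite{Kneser}.

\medskip
In Section \ref{sec:prelim} we split the main results into existence and obstruction theorems, and gather the tools that we need. Section \ref{sec:existence} contains the existence proofs and Section \ref{sec:obstructions} the obstructions. These are combined in Section \ref{sec:proofs}. The computations for the model metrics are left to the Appendix.

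\medskip
\textbf{Notation:} We write $t^+=\max\{t,0\}$. The curvatures of a metric $g$ are $K_g$ and $h_g$, with $h_g=1$ for the Euclidean unit disk. The group of diffeomorphisms of $\Sigma$ isotopic to the identity is $\Diff_0$. A circle of radius $r$ in $\M_k$ has geodesic curvature $\ct_k(r)$, equal to $\sqrt k\cot(\sqrt k\,r)$, $1/r$ or $\sqrt{-k}\coth(\sqrt{-k}\,r)$ according to the sign of $k$; here $r<\pi/\sqrt k$ if $k>0$.

\section{Statement of the Main Results and Preliminaries}\label{sec:prelim}

Throughout the paper we set $m=(-\uh)^+$. By \eqref{eq:Phi}, inequality \eqref{eq:packing} fails if and only if $\uK+\uh_i^2\geq[(-\uh-\uh_i)^+]^2$. We may replace $-\uh$ by $m$ here, since both positive parts vanish when $\uh\geq0$. Hence \eqref{eq:packing} is equivalent to
\begin{equation}\label{eq:packing2}
\uK+\uh_i^2<\big[(m-\uh_i)^+\big]^2.
\end{equation}
Theorems \ref{thm:main} and \ref{thm:classes} will follow from the next four results.

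\begin{theorem}\label{thm:ex+}
Let $\chi(\Sigma)\geq0$. If $(K,h)$ satisfies the corresponding condition \emph{(a)} or \emph{(b)} of Theorem \ref{thm:main}, then it is realizable in every conformal class.
\end{theorem}

\begin{theorem}\label{thm:ex-}
Let $\chi(\Sigma)<0$. If \eqref{eq:packing2} holds for all $i$, then $(K,h)$ is realizable. If \emph{(i)} or \emph{(ii)} of Theorem \ref{thm:classes} holds, then it is realizable in every conformal class.
\end{theorem}

\begin{theorem}\label{thm:ob-}
Let $\chi(\Sigma)<0$, and let $g$ be a metric with curvatures $(K,h)$. Let $L_i$ be the length of $\Gamma_i$ for the hyperbolic metric with geodesic boundary conformal to $g$. Then, for every $i$,
\begin{equation}\label{eq:sharp}
\uK+\uh_i^2<\Big[\big(m\tanh(L_i/2)-\uh_i\big)^+\Big]^2.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:ob+}
Let $\chi(\Sigma)\geq0$. Every realizable pair satisfies the corresponding condition \emph{(a)} or \emph{(b)} of Theorem \ref{thm:main}.
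\end{theorem}

\subsection{The model metrics}
We use the uniformization theorem for surfaces with boundary, see \cite{OPS} or \cite[Proposition 3.1]{LMR}. If $\chi(\Sigma)<0$, each conformal class contains a unique hyperbolic metric with geodesic boundary. If $\chi(\Sigma)\geq0$, then $(\Sigma,\tilde g)$ is conformally diffeomorphic to $\overline\D$, to a flat cylinder $[0,T]\times\mathbb S^1$ with $\Gamma_1=\{t=0\}$, or to the quotient of such a cylinder by $(t,\theta)\mapsto(T-t,\theta+\pi)$. We identify $\overline\D\setminus\{0\}$ with $[0,\infty)\times\mathbb S^1$ through $x=e^{-t+i\theta}$.

Setting $v=e^{-u/2}$ in \eqref{eq:P}, we see that the metric $g=v^{-2}\tilde g$ has curvatures
\begin{equation}\label{eq:v}
K_g=v\Delta v-|\nabla v|^2+\tilde Kv^2,\qquad h_g=-\partial_\nu v+\tilde hv.
\end{equation}
Given a metric $g_0$, let $N(g_0)$ be the space of solutions of the linearized problem
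\[
-\Delta\psi=2K_{g_0}\psi\ \text{ in }\Sigma,\qquad\partial_\nu\psi=h_{g_0}\psi\ \text{ on }\partial\Sigma,
\]
where $\Delta$ and $\nu$ refer to $g_0$. Define
\[
U^+=\{f\in\R^3: f\geq P_\lambda\text{ for some }\lambda\},\qquad U^-=\{f\in\R^3: f\leq P_\lambda\text{ for some }\lambda\}.
\]
These sets are closed, because for $f=(k,c_1,c_2)$ such a $\lambda$ lies between $c_1$ and $-c_2$. If $f\notin U^+\cup U^-$, then
\begin{equation}\label{eq:noncomp}
(c_1+c_2)(k+\lambda^2)<0\quad\text{for all $\lambda$ in the closed interval with endpoints $c_1$, $-c_2$}.
\end{equation}
Indeed, for such $\lambda$ the last two entries of $f-P_\lambda$ are both nonnegative if $c_1+c_2\geq0$, and both nonpositive if $c_1+c_2\leq0$. For fixed $T>0$ we can therefore define, on $\R^3\setminus(U^+\cup U^-)$,
\[
\alpha(k,c_1,c_2)=\frac1T\left|\int_{c_1}^{-c_2}\frac{d\lambda}{\sqrt{|k+\lambda^2|}}\right|>0 .
\]
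This function is smooth. Its three partial derivatives never vanish, and $\partial_{c_1}\alpha$, $\partial_{c_2}\alpha$ have the same sign. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:models}
\begin{itemize}
\item[\emph{(i)}] Let $(k,c)$ be circular. There is a radial conformal metric $g_0$ on $\overline\D$ with curvatures $(k,c)$, and $N(g_0)$ is spanned by $x_j/(\Phi(k,c)^2+k|x|^2)$, $j=1,2$. The denominator is positive on $\overline\D$.
\item[\emph{(ii)}] Let $f\notin U^+\cup U^-$. There is a conformal metric $g_0$ on $[0,T]\times\mathbb S^1$ with curvatures $f$, and $N(g_0)=\{0\}$ if $\alpha(f)\notin\N$.
\item[\emph{(iii)}] Let $f=P_\lambda$. There is a conformal metric $g_0$ on $[0,T]\times\mathbb S^1$ with curvatures $f$, and $N(g_0)$ is spanned by a positive function.
\end{itemize}
If the last two entries of $f$ coincide, \emph{(ii)} and \emph{(iii)} also hold on the M\"obius band.
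\end{lemma}

\subsection{Analytic tools}
The obstructions rely on the strong maximum principle and the Hopf lemma, in the following form.

\begin{lemma}\label{lem:hopf}
Let $\Omega$ be a connected Riemannian surface with smooth boundary, possibly noncompact, and let $V$ be a smooth vector field. If a smooth function $z$ satisfies $\Delta z+V\cdot\nabla z\geq0$ in $\Omega$ and $\partial_\nu z\leq0$ on $\partial\Omega$, and attains its supremum, then it is constant.
\end{lemma}

For the existence results we set $Y=L^2(\Sigma)\times L^2(\partial\Sigma)$, and we let $\mathcal O$ be the closure in $Y$ of the orbit $\{(K\circ\varphi,h\circ\varphi):\varphi\in\Diff_0\}$. We need a variant of the approximation lemma of \cite{KW75}. Notice that the cyclic order of the boundary values has to be respected.

\begin{lemma}\label{lem:orbit}
Let $D_1$ be a smooth closed disk in the interior of $\Sigma$. Let $\hat K=k_1$ on $D_1$ and $\hat K=k_2$ elsewhere, with $k_1,k_2\in[\uK,\oK]$. Suppose that each $\Gamma_i$ is divided into consecutive arcs $J_1,\dots,J_n$, $n\geq1$, and that $\hat h=h(q_l)$ on $J_l$, where $q_1,\dots,q_n\in\Gamma_i$ are distinct points in the same cyclic order as the arcs. Then $(\hat K,\hat h)\in\mathcal O$.
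\end{lemma}

\begin{proof}
Fix $\delta>0$. On each $\Gamma_i$, take an orientation preserving diffeomorphism which sends each $J_l$, except for a set of length less than $\delta$, into a neighborhood of $q_l$ where $|h-h(q_l)|<\delta$. Using a collar, extend these maps to $\varphi_1\in\Diff_0$.

Since $\operatorname{int}\Sigma\setminus D_1$ is connected, it contains a smooth closed disk $D_2$ such that $\Sigma\setminus(D_1\cup D_2)$ has area less than $\delta$. For instance, shrink slightly the triangles of a triangulation and join them by thin strips along a tree. The sets $O_j=\{|K\circ\varphi_1-k_j|<\delta\}\cap\operatorname{int}\Sigma$ are open and nonempty. There is $\varphi_2\in\Diff_0$, equal to the identity near $\partial\Sigma$, with $\varphi_2(D_j)\subset O_j$ for $j=1,2$. To obtain it, choose an isotopy that moves the centers of the $D_j$ to distinct points of the $O_j$, and precede it by a contraction of each $D_j$ to a small neighborhood of its center.

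The pair $(K,h)\circ\varphi_1\circ\varphi_2$ is bounded independently of $\delta$, and differs from $(\hat K,\hat h)$ by less than $\delta$ outside sets of measure $O(\delta)$. Let $\delta\to0$.
\end{proof}

Let now $g_0$ be a metric whose curvature pair $f_0=(K_0,h_0)$ is locally constant, and let $\psi_1,\dots,\psi_n$ be a basis of $N(g_0)$. Integrating with respect to $g_0$, define $\Pi:Y\to\R^n$ by
\[
\Pi(F_1,F_2)=\Big(\int_\Sigma F_1\psi_j+\int_{\partial\Sigma}F_2\psi_j\Big)_{j=1}^n .
\]

\begin{proposition}\label{prop:reduction}
The pair $(K,h)$ is realizable in $[g_0]$ in each of the following cases.
\begin{itemize}
\item[\emph{(i)}] $n=0$ and $f_0\in\mathcal O$.
\item[\emph{(ii)}] $n\geq1$, and there is $F\in Y$ with $f_0+\e F\in\mathcal O$ for all small $\e>0$. Moreover, there are a closed ball $B\subset\R^n$ and a family $\sigma_y\in\Diff_0$, $y\in B$, continuous in the $C^1$ topology, such that $y\mapsto\Pi(F\circ\sigma_y)$ does not vanish on $\partial B$ and has nonzero Brouwer degree at $0$.
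\end{itemize}
\end{proposition}

\begin{proof}
For $f=(\hat K,\hat h)\in Y$ and $u\in H^1(\Sigma)$, consider the energy
\[
\mathcal I_f(u)=\int_\Sigma\Big(\frac12|\nabla u|^2+2K_0u-2\hat Ke^u\Big)+\int_{\partial\Sigma}\big(2h_0u-4\hat he^{u/2}\big).
\]
By the Moser--Trudinger inequality and its trace version, $u\mapsto e^u$ and $u\mapsto e^{u/2}$ are smooth maps from $H^1(\Sigma)$ to $L^4(\Sigma)$ and $L^4(\partial\Sigma)$, respectively. Hence $\mathcal I_f(u)$ is smooth in $(u,f)$. If $f$ is smooth, the critical points of $\mathcal I_f$ are smooth \cite{Cherrier} and solve \eqref{eq:P} with $\tilde g=g_0$ and data $f$.

We have $\mathcal I_{f_0}'(0)=0$, and $\mathcal I_{f_0}''(0)$ is a symmetric compact perturbation of the identity with kernel $N=N(g_0)$. The implicit function theorem gives a smooth map $f\mapsto u(f)\in N^\perp$, defined near $f_0$, such that $u(f_0)=0$ and $\mathcal I_f'(u(f))$ vanishes on $N^\perp$. If $n=0$, it suffices to take $f$ in the orbit of $(K,h)$ and close to $f_0$.

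In case (ii), set $\Theta(f)=(\mathcal I_f'(u(f))\psi_j)_{j=1}^n$. Then $u(f)$ is a critical point if and only if $\Theta(f)=0$. Since $\psi_j\in N$, we have $\Theta(f_0)=0$ and $\Theta'(f_0)=-2\Pi$. The operators $f\mapsto f\circ\sigma_y$ are uniformly bounded on $Y$, are strongly continuous in $y$, and fix $f_0$. Consequently,
\[
\Theta\big((f_0+\e F)\circ\sigma_y\big)=-2\e\,\Pi(F\circ\sigma_y)+o(\e)\quad\text{uniformly in }y\in B .
\]
Fix $\e$ so small that the left-hand side has no zeros on $\partial B$ and has nonzero degree. The same is then true for $y\mapsto\Theta(f\circ\sigma_y)$, if $f$ is an element of the orbit close enough to $f_0+\e F$. So $\Theta(f\circ\sigma_y)=0$ for some $y$, and $f\circ\sigma_y$ belongs to the orbit.
\end{proof}

\section{Existence of solutions of the rearranged problems}\label{sec:existence}

In this section we prove Theorems \ref{thm:ex+} and \ref{thm:ex-}. Conditions (a) and (b) are invariant under diffeomorphisms. Hence, for Theorem \ref{thm:ex+}, we can assume that $(\Sigma,\tilde g)$ is $\overline\D$, a flat cylinder, or its M\"obius quotient.

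\subsection{The disk}
\begin{proof}[Proof of Theorem \ref{thm:ex+} for the disk]
If $K$ and $h$ are constant, we apply Lemma \ref{lem:models} (i). In the other two cases we use Proposition \ref{prop:reduction} (ii) with the metric $g_0$ of that lemma.

\medskip\noindent
\textit{Case 1: $K$ is nonconstant.} Being circular is an open condition, so there is $k\in(\uK,\oK)$ such that $f_0=(k,\oh)$ is circular. Let $F=(\mathbf 1_{\{|x|\leq1/4\}},0)$. By Lemma \ref{lem:orbit}, $f_0+\e F\in\mathcal O$ for small $\e$. Take $\beta\in C_c^\infty(\D)$ equal to $1$ on $\{|x|\leq3/4\}$. For $|y|\leq1/2$, let $\sigma_y$ be the time-one map of the vector field $-\beta(x)y$. Then
\[
\Pi(F\circ\sigma_y)=\int_{|x-y|\leq1/4}\varrho(x)\,x\,dx
\]
for a positive weight $\varrho$. If $|y|=1/2$, this vector has positive scalar product with $y$. So the degree is $1$.

\medskip\noindent
\textit{Case 2: $K\equiv k$ and $h$ is nonconstant.} Take $c$ as in (a), and set $f_0=(k,c)$ and $F=(0,\eta)$, where $\eta=\sign(\cos2\theta)$. For small $\e>0$, by the intermediate value theorem, $h$ takes the values $c+\e,c-\e,c+\e,c-\e$ at four cyclically ordered points. Hence $f_0+\e F\in\mathcal O$. Let $\sigma_y(x)=(x+y)/(1+\bar yx)$, in complex notation, and let $H_\eta$ be the harmonic extension of $\eta$. Up to a positive constant factor, $\Pi(F\circ\sigma_y)$ equals
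\[
\int_{\partial\D}(\eta\circ\sigma_y)\,x\,d\theta=\pi\nabla(H_\eta\circ\sigma_y)(0)=\pi(1-|y|^2)\nabla H_\eta(y).
\]
Since $H_\eta(y)=\frac4\pi(y_1^2-y_2^2)+O(|y|^6)$, the degree on a small ball centered at $0$ is $-1$.
\end{proof}

\subsection{The annulus and the M\"obius band}
\begin{proof}[Proof of Theorem \ref{thm:ex+} for $\chi(\Sigma)=0$]
On the annulus, let
\[
Q=[\uK,\oK]\times[\uh_1,\oh_1]\times[\uh_2,\oh_2].
\]
On the M\"obius band, let $Q=\{(k,c,c):k\in[\uK,\oK],\ c\in[\uh,\oh]\}$. By Lemma \ref{lem:orbit}, each point of $Q$, seen as a locally constant pair, belongs to $\mathcal O$. If $Q$ is a single point, Lemma \ref{lem:models} gives the required metric. Otherwise, (b) says that the lowest vertex $f_-$ of $Q$ is not in $U^+$ and the highest vertex $f_+$ is not in $U^-$.

\medskip\noindent
\textit{Case 1: there is $f_0\in Q\setminus(U^+\cup U^-)$.} Moving $f_0$ slightly inside $Q$, parallel to a nondegenerate side, we can assume that $\alpha(f_0)\notin\N$. We conclude by Lemma \ref{lem:models} (ii) and Proposition \ref{prop:reduction} (i).

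\medskip\noindent
\textit{Case 2: $Q\subset U^+\cup U^-$.} Then $f_-\in U^-\setminus U^+$ and $f_+\in U^+\setminus U^-$. Since $U^\pm$ are closed, the open segment between $f_-$ and $f_+$ contains a point $f_0\in U^+\cap U^-$. The inequalities $P_\lambda\leq f_0\leq P_{\lambda'}$ force $\lambda=\lambda'$, so $f_0=P_\lambda$. Take $g_0$ as in Lemma \ref{lem:models} (iii).

At least one of the functions $K$, $h|_{\Gamma_i}$ is nonconstant, and the corresponding entry of $f_0$ lies strictly between its minimum and its maximum. If this function is $K$, let $F$ be $1$ on an interior disk, $-1$ on the rest of $\Sigma$, and $0$ in its boundary entry. If it is $h|_{\Gamma_i}$, let $F$ be $1$ on an arc of $\Gamma_i$, $-1$ on the rest of $\Gamma_i$, and $0$ in the other entries. By Lemma \ref{lem:orbit}, $f_0+\e F\in\mathcal O$ for small $\e$.

As in the proof of that lemma, there are $\sigma_1,\sigma_{-1}\in\Diff_0$ for which the preimage of the disk (or arc) has almost full measure and almost zero measure, respectively. Since $N(g_0)$ is spanned by a positive function, we can choose them with $\Pi(F\circ\sigma_{-1})<0<\Pi(F\circ\sigma_1)$. Join them by an isotopy $\sigma_y$, $y\in[-1,1]$, and apply Proposition \ref{prop:reduction} (ii).
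\end{proof}

\subsection{Negative Euler characteristic}
Here $\chi(\Sigma)<0$. We first show that it is enough to find a metric $g_0$ with
\begin{equation}\label{eq:super}
K_{g_0}>\uK\ \text{ on }\Sigma,\qquad h_{g_0}>\uh_i\ \text{ on }\Gamma_i,\quad i=1,\dots,b.
\end{equation}

\begin{proposition}\label{prop:super}
If $g_0$ satisfies \eqref{eq:super}, then $(K,h)$ is realizable in $[g_0]$.
\end{proposition}

\begin{proof}
We take $\tilde g=g_0$. By Lemma \ref{lem:orbit} there are pairs $(K_n,h_n)$ in the orbit of $(K,h)$ with $K_n\to\uK$ in $L^2(\Sigma)$ and $h_n\to\uh_i$ in $L^2(\Gamma_i)$. They are uniformly bounded, so they converge in every $L^p$, $p<\infty$. Let $u_n$ solve
\[
-\Delta u_n+u_n=2(K_n-\uK)\ \text{ in }\Sigma,\qquad\partial_\nu u_n=2(h_n-\uh_i)\ \text{ on }\Gamma_i .
\]
Then $u_n$ is smooth, and $u_n\to0$ uniformly by elliptic estimates. For large $n$,
\begin{align*}
-\Delta u_n+2K_{g_0}-2K_ne^{u_n}&=2(K_{g_0}-\uK)-u_n+2K_n(1-e^{u_n})>0,\\
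\partial_\nu u_n+2h_{g_0}-2h_ne^{u_n/2}&=2(h_{g_0}-\uh_i)+2h_n(1-e^{u_n/2})>0.
\end{align*}
Fix such an $n$. Then $u_n$ is a supersolution of \eqref{eq:P} with data $(K_n,h_n)$.

Let $c=4\pi\chi(\Sigma)/(|\Sigma|+|\partial\Sigma|)<0$. By the Gauss--Bonnet theorem, the linear problem $-\Delta w+2K_{g_0}=c$, $\partial_\nu w+2h_{g_0}=c$ has a solution. If $C$ is a large constant, $w-C$ is a subsolution and lies below $u_n$. The method of sub- and supersolutions \cite{Amann} gives a solution between them, which is smooth.
\end{proof}

\begin{lemma}\label{lem:all}
Under \emph{(i)} or \emph{(ii)} of Theorem \ref{thm:classes}, every conformal class $[\tilde g]$ contains a metric satisfying \eqref{eq:super}.
\end{lemma}

\begin{proof}
Case (i) can be deduced from \cite[Theorem 1.1]{LMR} or \cite{Rupflin}, but there is a short direct construction. Fix $\beta>0$ with $\max_i\uh_i<\beta<\sqrt{-\uK}$. Take a smooth function $\vartheta:[0,\infty)\to[0,1]$ with compact support and $\vartheta(0)=1$, and set
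\[
\zeta(t)=1+\int_0^t\vartheta\big(\delta\log(1+s)\big)\,ds .
\]
Then $\zeta$ is eventually constant, $1\leq\zeta\leq1+t$, and $|\zeta''|\leq\delta\|\vartheta'\|_\infty/(1+t)$. So we can fix $\delta>0$ with $\inf\beta^2(\zeta\zeta''-\zeta'^2)>\uK$. Let $d$ be the $\tilde g$-distance to $\partial\Sigma$. For small $\e$ the function $v=\beta\e\,\zeta(d/\e)$ is smooth. By \eqref{eq:v}, the curvatures of $v^{-2}\tilde g$ are
\[
\beta^2(\zeta\zeta''-\zeta'^2)(d/\e)+O(\e)\qquad\text{and}\qquad\beta+O(\e),
\]
and \eqref{eq:super} follows.

In case (ii), say that $\uh_1<0$. Solve $-\Delta w+2\tilde K=1$ in $\Sigma$, with $\partial_\nu w+2\tilde h$ equal to $1$ on $\Gamma_i$ for $i\geq2$, and equal on $\Gamma_1$ to the constant required by the compatibility condition. The metric $e^{w+C}\tilde g$ has positive curvatures on $\Sigma$ and on $\Gamma_i$, $i\geq2$. Its geodesic curvature on $\Gamma_1$ tends to $0>\uh_1$ as $C\to+\infty$.
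\end{proof}

In the remaining range the conformal class has to be chosen as well.

\begin{proposition}\label{prop:glue}
Let $m>0$, $-m\leq a<m$ and $k<m^2-2ma$. Then $\Sigma$ has a metric with Gaussian curvature larger than $k$, and with geodesic curvature larger than $-m$ on $\Gamma_1$ and larger than $a$ on $\Gamma_2,\dots,\Gamma_b$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Choice of the radii.} Since $a<m$, we can fix $\kappa$ with
\[
\max\{k,-m^2\}<\kappa<m^2-2ma .
\]
Then $(\kappa,m)$ is circular, so $m=\ct_\kappa(r_0)$ for some $r_0>0$. Moreover $\kappa<3m^2$, because $a\geq-m$. If $\kappa>0$, this gives $3r_0<\pi/\sqrt\kappa$. By the double angle formula,
\[
\ct_\kappa(2r_0)=\frac{m^2-\kappa}{2m}>a .
\]
Hence we can choose $r>r_0$ and $\delta>0$ such that, with $R=2r+\delta$,
\begin{equation}\label{eq:radii}
-\ct_\kappa(r)>-m,\qquad\ct_\kappa(R)>a,\qquad 3R<2\pi/\sqrt\kappa\ \text{ if }\kappa>0 .
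\end{equation}

\textbf{Step 2: The two pieces.} By \eqref{eq:radii}, there is a convex equilateral geodesic triangle of side $R$ in $\M_\kappa$. Remove from it the open disks of radius $r$ centered at the vertices. The closures of these disks are disjoint. None of them meets the opposite side, since each point of that side is within distance $R/2$ of another vertex, and $R/2>r$. We obtain a right-angled hexagon $\mathcal T$. Its sides are, alternately, geodesic segments of length $\delta$ and arcs of geodesic curvature $-\ct_\kappa(r)$. We call the latter \emph{small arcs}.

Next, take one half of a geodesic disk of radius $R$ in $\M_\kappa$. Remove the two open disks of radius $r$ centered on the diameter at distance $R/2$ from the center. This leaves a right-angled hexagon with geodesic sides of lengths $\delta/2$, $\delta$, $\delta/2$. Glue the two sides of length $\delta/2$, identifying points at the same distance from the center. The result is an annulus $\mathcal A$. One of its boundary components has geodesic curvature $\ct_\kappa(R)$. The other one consists of a small arc and a geodesic side of length $\delta$.

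Any isometric gluing of two geodesic sides of these pieces produces a smooth metric with smooth boundary. Indeed, neighborhoods of the two sides can be placed in $\M_\kappa$ on opposite sides of one geodesic, and the arcs meeting at an endpoint then lie on the same circle.

\medskip
\textbf{Step 3: The gluing pattern.} If we collapse each small arc to a point, $\mathcal T$ becomes a triangle and $\mathcal A$ becomes a monogon with a hole. Let $\Sigma'$ be the surface obtained from $\Sigma$ by collapsing $\Gamma_1$ to a point $p$. Put $l=4\mathfrak g$ if $\Sigma$ is orientable of genus $\mathfrak g$, and $l=2\mathfrak g$ if it is nonorientable with $\mathfrak g$ crosscaps. Then $\Sigma'$ is obtained from a polygon with $n=l+b-1$ sides: the first $l$ sides are identified in the standard way, and a monogon with a hole is attached to each of the others. All the vertices become the point $p$.

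Since $\chi(\Sigma)<0$, either $n\geq3$, or $n=2$ and $\Sigma$ is a pair of pants. In the first case we divide the polygon into $n-2$ triangles by diagonals. In the second case we discard it and glue the two monogons to each other. Now glue copies of $\mathcal T$ and $\mathcal A$ along their geodesic sides following the same pattern. We obtain $\Sigma'$ minus an open disk around $p$, which is diffeomorphic to $\Sigma$, and the small arcs form $\Gamma_1$. The curvatures are $\kappa$ on $\Sigma$, $-\ct_\kappa(r)$ on $\Gamma_1$, and $\ct_\kappa(R)$ on the other components. We conclude by \eqref{eq:radii}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex-}]
The second assertion follows from Lemma \ref{lem:all} and Proposition \ref{prop:super}. For the first one, let $a=\max_i\uh_i$. If $a\geq m$, then \eqref{eq:packing2} gives $\uK+a^2<0$, so (i) of Theorem \ref{thm:classes} holds. If $a<m$, then $m=-\uh>0$ and $a\geq-m$, and \eqref{eq:packing2} gives $\uK<m^2-2ma$. Label the components so that $\uh_1=-m$. Proposition \ref{prop:glue} provides a metric satisfying \eqref{eq:super}, and Proposition \ref{prop:super} applies.
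\end{proof}

\section{Obstructions}\label{sec:obstructions}

\subsection{The packing inequality}
\begin{proof}[Proof of Theorem \ref{thm:ob-}]
Write $g=v^{-2}\tilde g$, where $\tilde g$ is hyperbolic with geodesic boundary. Fix $i$ and set
\[
L=L_i,\qquad a=\uh_i,\qquad\mu=m\tanh(L/2),\qquad\rho=(\mu-a)^+ .
\]
Suppose by contradiction that
\begin{equation}\label{eq:contra}
K+a^2\geq\rho^2\quad\text{on }\Sigma .
\end{equation}
Observe that $a+\rho=\max\{a,\mu\}\geq0$. If $a+\rho=0$, then $m=0$, so $h\geq0$ and $a=\rho=0$. Then \eqref{eq:contra} gives $K\geq0$, which contradicts \eqref{eq:GB}. Hence
\begin{equation}\label{eq:arho}
a+\rho>0,\qquad a+\rho\geq\mu .
\end{equation}

\textbf{Step 1: The universal cover.} The universal cover of $(\Sigma,\tilde g)$ is a closed convex set $\Omega\subset\mathbb H^2$. Its complement is a union of pairwise disjoint open half-planes $H_0,H_1,\dots$, bounded by geodesics $\gamma_0,\gamma_1,\dots$. Distinct $\gamma_j$ are at positive distance, because $\partial\Sigma$ has a collar. We assume that $\gamma_0$ covers $\Gamma_i$.

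We use the hyperboloid model, with $\langle X,X\rangle=-X_0^2+X_1^2+X_2^2$, and Fermi coordinates around $\gamma_0$:
\[
X(r,s)=(\cosh r\cosh s,\ \cosh r\sinh s,\ \sinh r),\qquad\gamma_0=\{r=0\},\quad\Omega\subset\{r\geq0\}.
\]
The translation $s\mapsto s+L$ is a deck transformation. For $j\geq1$, the common perpendicular of $\gamma_0$ and $\gamma_j$ is a segment $\{s=s_j,\ 0\leq r\leq d_j\}$. The outward unit normal to $\Omega$ along $\gamma_j$ is the constant vector
\[
\nu_j=\partial_rX(d_j,s_j)=(\sinh d_j\cosh s_j,\ \sinh d_j\sinh s_j,\ \cosh d_j),
\]
and
\[
H_j=\{\langle X,\nu_j\rangle>0\}=\{\tanh r>\tanh d_j\cosh(s-s_j)\}.
\]
Therefore the ray $\{s=\bar s,\ r\geq0\}$ meets $H_j$ if and only if $\bar s$ belongs to the interval
\[
I_j=(s_j-l_j,s_j+l_j),\qquad\text{where }\cosh l_j=\coth d_j .
\]
In that case the ray lies in $H_j$ for all large $r$. Hence the bounded open intervals $I_j$ are pairwise disjoint.

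This has two consequences. First, $I_j+L$ is another one of these intervals, so $2l_j\leq L$ and
\begin{equation}\label{eq:collar}
\frac1{\cosh d_j}=\tanh l_j\leq\tanh(L/2).
\end{equation}
Second, the $I_j$ cannot cover $\R$, which is connected. Translating the coordinate $s$, we assume that $0\notin\bigcup_jI_j$. Then the ray $\{s=0,\ r\geq0\}$ lies in $\Omega$, and
\begin{equation}\label{eq:ray}
\sinh d_j\cosh s_j\geq\cosh d_j\quad\text{for all }j\geq1 .
\end{equation}

\textbf{Step 2: The comparison function.} Define
\[
w=\rho X_0+aX_2=\rho\cosh r\cosh s+a\sinh r .
\]
As the restriction of a linear function to the hyperboloid, $w$ satisfies
\begin{equation}\label{eq:w}
\Delta w=2w,\qquad w^2-|\nabla w|^2=\rho^2-a^2 .
\end{equation}
On $\gamma_0$ we have $\partial_\nu w=-a$. On $\gamma_j$, $j\geq1$, we use \eqref{eq:ray}, \eqref{eq:arho} and \eqref{eq:collar}:
\[
\partial_\nu w=\rho\sinh d_j\cosh s_j+a\cosh d_j\geq(\rho+a)\cosh d_j\geq\mu\cosh d_j\geq m .
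\]
Lift $v$, $K$ and $h$ to $\Omega$. Since $h\geq a$ on $\gamma_0$ and $h\geq-m$ everywhere, we have $\partial_\nu w\geq-h$ on all of $\partial\Omega$.

By \eqref{eq:v}, $K=v\Delta v-|\nabla v|^2-v^2$ and $\partial_\nu v=-h$. Set $z=v-w$. Using \eqref{eq:w} and \eqref{eq:contra}, we obtain
\begin{equation}\label{eq:z}
\begin{cases}
v\Delta z-\nabla(v+w)\cdot\nabla z=K+a^2-\rho^2+z^2\geq0&\text{in }\Omega,\\
\partial_\nu z\leq0&\text{on }\partial\Omega .
\end{cases}
\end{equation}

\textbf{Step 3: Conclusion.} We claim that $z$ attains its supremum. Recall that $v$ is bounded. If $\rho>0$, then $0\leq X_2\leq X_0$ gives $w\geq\min\{\rho,\rho+a\}X_0$. Hence $z\to-\infty$ at infinity in $\Omega$. If $\rho=0$, then $a>0$ by \eqref{eq:arho}. In this case $z=v-a\sinh r$ is $L$-periodic in $s$, and tends to $-\infty$ uniformly as $r\to\infty$. This proves the claim.

By \eqref{eq:z} and Lemma \ref{lem:hopf}, $z$ is constant, so $w$ is bounded on $\Omega$. But $w\to+\infty$ along the ray $\{s=0\}$, because $\rho+a>0$. This is a contradiction.
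\end{proof}

\subsection{Comparison with horocycles}
In the next result, (ii) is essentially \cite[Theorem 1.2]{LRR25}, and the case of lower bounds in (i) is a two-dimensional instance of \cite{CK}. All cases follow from one computation.

\begin{proposition}\label{prop:horo}
Let $(K,h)$ be the curvature pair of a metric $g$ on $\Sigma$.
\begin{itemize}
\item[\emph{(i)}] If $\Sigma$ is an annulus and $(K,h)\geq P_\lambda$ or $(K,h)\leq P_\lambda$, then $(K,h)\equiv P_\lambda$.
\item[\emph{(ii)}] If $\Sigma$ is a disk, then $(\oK,\oh)$ is circular.
\end{itemize}
\end{proposition}

\begin{proof}
Write $g=v^{-2}(dt^2+d\theta^2)$ on $[0,T]\times\mathbb S^1$ or on $[0,\infty)\times\mathbb S^1$, respectively. By \eqref{eq:v}, the function $z=v-\lambda t$ satisfies
\[
v\Delta z-\nabla(v+\lambda t)\cdot\nabla z=K+\lambda^2,
\]
with $\partial_\nu z=\lambda-h$ on $\{t=0\}$ and, on the annulus, $\partial_\nu z=-\lambda-h$ on $\{t=T\}$. In case (i), Lemma \ref{lem:hopf} applies to $z$ or to $-z$. So $z$ is constant, and $(K,h)\equiv P_\lambda$.

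If (ii) fails, then $\oK\leq0$, and $K\leq-\lambda^2$, $h\leq\lambda$ for $\lambda=\sqrt{-\oK}$. Since $g$ is smooth at the origin, $e^{-t}v$ is bounded below by a positive constant, so $z\to+\infty$ as $t\to\infty$. Thus $-z$ is nonconstant and attains its supremum, contrary to Lemma \ref{lem:hopf}.
\end{proof}

\subsection{The four vertex condition}
\begin{proposition}\label{prop:four}
Let $g$ be a metric on $\overline\D$ with constant Gaussian curvature $k$ and nonconstant geodesic curvature $h$. Then $h-c$ changes sign at least four times for some $c$ such that $(k,c)$ is circular.
\end{proposition}

\begin{proof}
For $p\in\partial\D$, let $\gamma_p$ be the unit speed geodesic leaving $p$ orthogonally to the boundary. Let $\tau(p)$ be the last time at which it minimizes the distance to $\partial\D$, and let $\xi(p)=\gamma_p(\tau(p))$ be the cut point. Denote by $Z$ the set of $p$ for which $\xi(p)$ is a focal point along $\gamma_p$. We use the following standard properties of the cut locus; see for instance \cite[Section 3]{Sakurai}.
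\begin{itemize}
\item[(C1)] The maps $\tau$ and $\xi$ are continuous, and $\tau(p)$ does not exceed the first focal time.
\item[(C2)] If $p\notin Z$, there is $q\neq p$ with $\xi(q)=\xi(p)$. Moreover $\xi$ is injective near $p$, since the normal exponential map is a local diffeomorphism at $(p,\tau(p))$.
\item[(C3)] For $p\neq q$, the segments $\gamma_p([0,\tau(p)])$ and $\gamma_q([0,\tau(q)])$ can meet only at a common endpoint $\xi(p)=\xi(q)$.
\end{itemize}
As the curvature is constant, $p\in Z$ if and only if $h(p)=\ct_k(\tau(p))$. In particular, $(k,h(p))$ is circular for $p\in Z$. Assume that the conclusion of the proposition is false.

\medskip
\textbf{Step 1: Either $Z=\emptyset$, or $Z=\{h=\oh\}$ is connected and $\xi$ is constant on it.} Let $p\in Z$, $R=\tau(p)$, and $J=\{h\geq h(p)\}$. The set $J$ is connected. Otherwise $h-c$ would change sign four times for $c$ slightly smaller than $h(p)$, and $(k,c)$ is circular for such $c$. Consider
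\[
J'=\{q\in J:\ h(q)=h(p),\ \xi(q)=\xi(p)\}\subset Z .
\]
This set is closed and contains $p$. We show that it is open in $J$.

Let $q\in J'$. The distance from $\xi(p)$ to $\partial\D$ is $R$. Hence the exponential map at $\xi(p)$ gives a local isometry from an open geodesic disk $B\subset\M_k$ of radius $R$ into $\D$. It extends continuously to $\overline B$ and maps some $\hat q\in\partial B$ to $q$. Embed a neighborhood of $q$ in $\overline\D$ isometrically in $\M_k$, in such a way that this map becomes the identity near $\hat q$. Then, near $\hat q$, the curve $\partial\D$ does not enter $B$. In polar coordinates around the center of $B$, it is therefore the graph of a function $R+f(\theta)$ with
\[
f\geq0,\qquad f(0)=f'(0)=0 .
\]
The geodesic curvature of such a graph has the form $G(f,f')-A(f,f')f''$, where $G$ and $A>0$ are smooth and $G(0,0)=\ct_k(R)=h(p)$. If a small one-sided neighborhood of $q$ lies in $J$, then $f''\leq C(f+|f'|)$ there. The one-dimensional Hopf lemma gives $f\equiv0$ on it. So each of its points $q'$ satisfies $h(q')=\ct_k(R)$ and is joined to $\xi(p)$ by a geodesic of length $R$. This geodesic minimizes the distance to the boundary, and $R$ is its focal time. By (C1), $\xi(q')=\xi(p)$, that is, $q'\in J'$.

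Thus $J'=J$, which implies $h(p)=\oh$ and $\{h=\oh\}\subset Z$. Since $p\in Z$ was arbitrary, Step 1 follows.

\medskip
\textbf{Step 2: Nested arcs.} The set $\partial\D\setminus Z$ is open, and it is nonempty because $h$ is nonconstant. By (C2) and Step 1, it contains a point $p$ with $\xi(p)\notin\xi(Z)$. Take $q\neq p$ with $\xi(q)=\xi(p)$. Then $q\notin Z$, and by Step 1 one of the two closed arcs with endpoints $p$, $q$ is disjoint from $Z$.

Among the nondegenerate closed subarcs of this arc whose endpoints have the same image under $\xi$, choose a shortest one. It exists by (C1) and the local injectivity in (C2). We denote it again by $[p,q]$. Let $p'$ be an interior point of it. By minimality, $\xi(p')\neq\xi(p)$. Take $q'\neq p'$ with $\xi(q')=\xi(p')$. By (C3), the broken geodesic from $p'$ to $q'$ through $\xi(p')$ is disjoint from the simple broken geodesic from $p$ to $q$ through $\xi(p)$. The Jordan curve theorem implies that $q'$ is interior to $[p,q]$. This contradicts minimality.
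\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ob+}]
For the disk, combine Propositions \ref{prop:horo} (ii) and \ref{prop:four}. For the annulus use Proposition \ref{prop:horo} (i), and for the M\"obius band apply it to the lifted metric.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\chi(\Sigma)\geq0$, the result is given by Theorems \ref{thm:ex+} and \ref{thm:ob+}. Let $\chi(\Sigma)<0$, and recall that \eqref{eq:packing} is equivalent to \eqref{eq:packing2}. This condition is sufficient by Theorem \ref{thm:ex-}. It is necessary by Theorem \ref{thm:ob-}, since $\tanh(L_i/2)<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classes}]
The case $\chi(\Sigma)\geq0$ follows again from Theorems \ref{thm:ex+} and \ref{thm:ob+}. If $\chi(\Sigma)<0$, conditions (i) and (ii) are sufficient by Theorem \ref{thm:ex-}.

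Conversely, let $(K,h)$ be realizable in every conformal class. For each $L>0$ there is a hyperbolic metric on $\Sigma$ whose boundary components are geodesics of length $L$. It is obtained by gluing hyperbolic pairs of pants \cite[Chapter 3]{Buser}; crosscaps are produced by identifying antipodal points of a boundary geodesic. The numbers $\uK$ and $\uh_i$ are invariant under $\Diff_0$. Hence \eqref{eq:sharp} holds with $L_i=L$, for all $i$ and all $L>0$. Letting $L\to0$, we get
\[
\uK+\uh_i^2<0\quad\text{if }\uh_i>0,\qquad\uK\leq0\quad\text{if }\uh_i\leq0 .
\]
In either case $\uK\leq0$. If $\uK<0$, we obtain (i). If $\uK=0$, then $\uh_i\leq0$ for all $i$, and $\uh<0$ by \eqref{eq:GB}. This is (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
Let $\chi(\Sigma)<0$ and choose $i$ with $\uh_i=\uh$. Then \eqref{eq:packing2} implies $\uK<3m^2$, which is impossible if $K\geq3$ and $h\geq-1$. For $K\equiv k$ and $h\equiv-1$, condition \eqref{eq:packing2} reads $k<3$.
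\end{proof}

\appendix
\section{}\label{sec:appendix}

Here we construct the model metrics and solve their linearized problems. The metrics are classical (see \cite{Jimenez} for the annulus), and the kernel on the disk appears in \cite[Lemma 2.3]{JLMR}.

\begin{proof}[Proof of Lemma \ref{lem:models}]
In each case $g_0=v(t)^{-2}(dt^2+d\theta^2)$, where $v>0$ and $v''=Ev$ for a constant $E$. By \eqref{eq:v}, the Gaussian curvature is $vv''-v'^2$. The geodesic curvature is $v'(0)$ on $\{t=0\}$ and $-v'(T)$ on $\{t=T\}$.

In case (i), let $\phi=\Phi(k,c)>0$. Then $\phi^2-k=2c\phi$ and $\phi^2+k=2\phi\sqrt{c^2+k}>0$. We take
\[
v=\frac{\phi^2e^t+ke^{-t}}{2\phi},\qquad E=1,\qquad\text{that is,}\qquad g_0=\frac{4\phi^2|dx|^2}{(\phi^2+k|x|^2)^2}.
\]

In case (ii), write $f=(k,c_1,c_2)$ and $\varsigma=-\sign(c_1+c_2)$. By \eqref{eq:noncomp} and the definition of $\alpha=\alpha(f)$, the solution of
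\[
p'=\varsigma\alpha\sqrt{\varsigma(k+p^2)},\qquad p(0)=c_1,
\]
is defined on $[0,T]$ and satisfies $p(T)=-c_2$. We take $v=\alpha^{-1}\sqrt{\varsigma(k+p^2)}$ and $E=\varsigma\alpha^2$. Then $v'=p$, $v''=Ev$ and $vv''-v'^2=k$. If $c_1=c_2$, uniqueness gives $p(T-t)=-p(t)$. So $v(T-t)=v(t)$, and $g_0$ descends to the M\"obius band.

In case (iii), we take $v=1+|\lambda|T+\lambda t$ and $E=0$. On the M\"obius band $\lambda=0$, and $v$ is constant.

It remains to compute $N(g_0)$. Put $W=v'/v$, so that $W'=K_{g_0}/v^2=E-W^2$. The Fourier coefficients $\psi_n(t)$, $n\in\mathbb Z$, of a function in $N(g_0)$ satisfy
\begin{equation}\label{eq:modes}
\psi_n''=(n^2-2W')\psi_n,\qquad\psi_n'+W\psi_n=0\ \text{ on the boundary}.
\end{equation}
Let $\omega=\psi_n'+W\psi_n$. Differentiating twice, we find
\[
\omega'=(n^2-E)\psi_n+W\omega,\qquad\omega''=n^2\omega .
\]
On the cylinder, $\omega(0)=\omega(T)=0$. On the disk, $\omega(0)=0$ and $\omega$ is bounded on $[0,\infty)$. In both cases $\omega\equiv0$. Hence $\psi_n$ is a multiple of $1/v$, and it vanishes unless $n^2=E$. Conversely, $1/v$ solves \eqref{eq:modes} when $n^2=E$.

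Thus $N(g_0)$ is spanned by $\cos\theta/v$ and $\sin\theta/v$ in case (i); these are multiples of $x_j/(\phi^2+k|x|^2)$. It is trivial in case (ii) if $\alpha\notin\N$, and it is spanned by $1/v$ in case (iii). For the M\"obius band it suffices to lift the solutions to the cylinder.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amann} H. Amann, \emph{On the existence of positive solutions of nonlinear elliptic boundary value problems}, Indiana Univ. Math. J. 21 (1971), 125--146.

\bibitem{Basmajian} A. Basmajian, \emph{The orthogonal spectrum of a hyperbolic manifold}, Amer. J. Math. 115 (1993), 1139--1159.

\bibitem{BLS} L. Battaglia and R. L\'opez-Soriano, \emph{A mean field problem approach for the double curvature prescription problem}, arXiv:2309.07735.

\bibitem{Berger} M. S. Berger, \emph{Riemannian structures of prescribed Gaussian curvature for compact 2-manifolds}, J. Differential Geom. 5 (1971), 325--332.

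\bibitem{Brendle} S. Brendle, \emph{A family of curvature flows on surfaces with boundary}, Math. Z. 241 (2002), 829--869.

\bibitem{Buser} P. Buser, \emph{Geometry and Spectra of Compact Riemann Surfaces}, Birkh\"auser, Boston, 1992.

\bibitem{Cherrier} P. Cherrier, \emph{Probl\`emes de Neumann non lin\'eaires sur les vari\'et\'es riemanniennes}, J. Funct. Anal. 57 (1984), 154--206.

\bibitem{CK} C. B. Croke and B. Kleiner, \emph{A warped product splitting theorem}, Duke Math. J. 67 (1992), 571--574.

\bibitem{CSV} T. Cruz, A. Silva Santos and F. Vit\'orio, \emph{Existence and obstructions for the curvature on compact manifolds with boundary}, arXiv:2204.03582.

\bibitem{CV} T. Cruz and F. Vit\'orio, \emph{Prescribing the curvature of Riemannian manifolds with boundary}, arXiv:1810.01311.

\bibitem{CR} S. Cruz-Bl\'azquez and D. Ruiz, \emph{Prescribing Gaussian and geodesic curvature on disks}, Adv. Nonlinear Stud. 18 (2018), 453--468.

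\bibitem{Dahlberg} B. E. J. Dahlberg, \emph{The converse of the four vertex theorem}, Proc. Amer. Math. Soc. 133 (2005), 2131--2135.

\bibitem{Ghomi} M. Ghomi, \emph{A Riemannian four vertex theorem for surfaces with boundary}, Proc. Amer. Math. Soc. 139 (2011), 293--303.

\bibitem{Gluck} H. Gluck, \emph{The converse to the four vertex theorem}, Enseign. Math. (2) 17 (1971), 295--309.

\bibitem{JLMR} A. Jevnikar, R. L\'opez-Soriano, M. Medina and D. Ruiz, \emph{Blow-up analysis of conformal metrics of the disk with prescribed Gaussian and geodesic curvatures}, Anal. PDE 15 (2022), 1897--1931.

\bibitem{Jimenez} A. Jim\'enez, \emph{The Liouville equation in an annulus}, Nonlinear Anal. 75 (2012), 2090--2097.

\bibitem{KW74} J. L. Kazdan and F. W. Warner, \emph{Curvature functions for compact 2-manifolds}, Ann. of Math. (2) 99 (1974), 14--47.

\bibitem{KW75} J. L. Kazdan and F. W. Warner, \emph{Existence and conformal deformation of metrics with prescribed Gaussian and scalar curvatures}, Ann. of Math. (2) 101 (1975), 317--331.

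\bibitem{Kneser} H. Kneser, \emph{Neuer Beweis des Vierscheitelsatzes}, Christiaan Huygens 2 (1922/23), 315--318.

\bibitem{LMR} R. L\'opez-Soriano, A. Malchiodi and D. Ruiz, \emph{Conformal metrics with prescribed Gaussian and geodesic curvatures}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 55 (2022), 1289--1328.

\bibitem{LRR25} R. L\'opez-Soriano, F. J. Reyes-S\'anchez and D. Ruiz, \emph{Prescribing curvatures in the disk via conformal changes of the metric: the case of negative Gaussian curvature}, J. Differential Equations 425 (2025), 246--273.

\bibitem{LRR26} R. L\'opez-Soriano, F. J. Reyes-S\'anchez and D. Ruiz, \emph{Conformal metrics on the disk with prescribed negative Gaussian curvature and boundary geodesic curvature}, arXiv:2602.15471.

\bibitem{OPS} B. Osgood, R. Phillips and P. Sarnak, \emph{Extremals of determinants of Laplacians}, J. Funct. Anal. 80 (1988), 148--211.

\bibitem{Pinkall} U. Pinkall, \emph{On the four-vertex theorem}, Aequationes Math. 34 (1987), 221--230.

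\bibitem{Ruiz} D. Ruiz, \emph{Conformal metrics of the disk with prescribed Gaussian and geodesic curvatures}, arXiv:2108.12815.

\bibitem{Rupflin} M. Rupflin, \emph{Hyperbolic metrics on surfaces with boundary}, arXiv:1807.04464.

\bibitem{Sakurai} Y. Sakurai, \emph{Rigidity of manifolds with boundary under a lower Ricci curvature bound}, Osaka J. Math. 54 (2017), 85--119.

\bibitem{Wang} G. Wang, \emph{Uniformization of surfaces with boundary and the application to the triple junction surfaces with negative Euler characteristic}, arXiv:2110.12656.

\bibitem{Xu} J. Xu, \emph{Trichotomy theorem for prescribed scalar and mean curvatures on compact manifolds with boundaries}, arXiv:2301.01014.

\end{thebibliography}

\end{document}
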